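# When do two domains behave like two half-spaces? A Wiener-type test and the two-sided angular derivative problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We characterize geometrically the points at which the harmonic functions of two disjoint open sets in $\mathbb R^N$ behave like those of complementary half-spaces, in the sense that the Alt–Caffarelli–Friedman limit is positive. No flatness, connectivity or thickness is assumed. In the plane we obtain a Euclidean necessary and sufficient condition for both Riemann maps of an arbitrary Jordan curve to have angular derivatives at a given point. We also determine which domains containing a half-space inherit its minimal harmonic function, and do the same for cylinders with narrow exterior. This removes the spacing hypothesis from Pres's theorem on comb-like domains.

## 1. Introduction

### Previous results

When does a perturbed half-space or cylinder keep the positive harmonic functions of the model? Benedicks [Be] answered this when the complement lies in a hyperplane, and Carroll and Gardiner [CG] gave a Wiener-type test in that setting. Ghergu and Pres [GP] treated complements lying in a cylindrical surface. Pres [P] treated the comb-like domains
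$$\mathbb R^N\setminus\bigcup_n\{|x'|\ge1,\ x_N=a_n\}\tag{1.1}$$
and obtained the criterion $\sum(a_{n+1}-a_n)^2<\infty$, assuming that nearby gaps are comparable.

For simply connected plane domains the question is essentially Ahlfors's angular derivative problem. General criteria are known in terms of extremal length and other conformal invariants [RW, BK]. Euclidean necessary and sufficient conditions are known under extra hypotheses, notably that a Lipschitz approximation of the domain deviates from the model by a finite amount on one side [Bu, Sa]; see [GM, Ch. V].

The two-sided problem asks when two disjoint domains behave like two half-spaces. Its history starts with Beurling's bound for a product of harmonic measures and the monotonicity formula of Alt, Caffarelli and Friedman [ACF]. The known necessary geometric conditions are Carleson's square function [BCGJ] and its spectral and capacitary refinements [FTV]. Allen, Kriventsov and Neumayer proved a sharp $L^2$ stability theorem [AKN1] and showed that the points in question form a rectifiable set [AKN2]. At a given point, a tangent is neither necessary [AK] nor sufficient [AKN2]. To my knowledge, no pointwise geometric characterization was known.

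### The main theorem

Let $N\ge2$ and $B_r=B(0,r)$. Let $u$ be continuous in $B_1$ and harmonic off $E=\{u=0\}$, with $0\in E$. Put $\Omega_\pm=\{\pm u>0\}$. The basic example is the difference of the Green functions of two disjoint Dirichlet-regular domains, with poles outside $B_1$. The functions $u^\pm$ are subharmonic, and by [ACF]
$$J(r)=\prod_\pm\frac1{r^2}\int_{B_r}\frac{|\nabla u^\pm|^2}{|x|^{N-2}}\,dx$$
is nondecreasing.

The following quantities depend only on the sets $\Omega_\pm$. The first is a dipole analogue of capacity:
$$p(r)=r^{-N}\inf\Big\{\int_{B_r}|\nabla v-e|^2:\ |e|=1,\ v\in C(B_r)\cap H^1(B_r),\ v=0\text{ on }E\Big\}.$$
For an affine function $L$, let $\operatorname{mis}(L,B)=|\{y\in B:\operatorname{sgn}L(y)\ne\operatorname{sgn}u(y)\}|$. Define
$$\beta(x,r)=r^{-N}\min\{\operatorname{mis}(L,B(x,20r)):\ |\nabla L|=1,\ |L(x)|\le10r\},$$
$$\kappa(x,r)=r^{2-N}\operatorname{cap}\big(E\cap\overline B(x,r),B(x,2r)\big),\qquad A(x)=\sup_{0<r\le2|x|}\kappa(x,r)\beta(x,r)^2 .$$
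Here cap is the usual condenser capacity. Thus $\beta$ measures non-flatness by volume, and $\kappa$ is the capacity density of $E$. Both are bounded. We also use the density condition
$$\liminf_{r\to0}r^{-N}|\Omega_\pm\cap B_r|>0\quad\text{for both signs.}\tag{D}$$

**Theorem 1.** *The following are equivalent.*

(i) *$J(0+)>0$.*

(ii) *(D) holds and $\int_0p(r)\,dr/r<\infty$.*

(iii) *(D) holds and $A(x)|x|^{-N}$ is integrable near $0$.*

*Suppose they hold. Put $c_N=1/|S^{N-1}|$ and $V(r)=c_N\int_{r<|x|<1}(1_{\Omega_+}-1_{\Omega_-})|x|^{-N}dx$. Then there are constants $C_\pm>0$ and unit vectors $e(r)$ such that, as $r\to0$,*
$$\frac{u^\pm(rx)}{C_\pm\, r\exp(\pm V(r))}-(e(r)\cdot x)^\pm\to0\quad\text{in }L^2(B_1).\tag{1.2}$$

In the basic example, $\omega_\pm=\Delta u^\pm$ are the harmonic measures. One always has $\omega_+(B_r)\omega_-(B_r)\le Cr^{2N-2}J(2r)^{1/2}$, while (1.2) gives $\omega_\pm(B_r)\asymp r^{N-1}\exp(\pm V(r))$. So Theorem 1 also says exactly when Beurling's bound $\omega_+(B_r)\omega_-(B_r)\lesssim r^{2N-2}$ is attained up to a constant.

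### Angular derivatives

Let $\Gamma$ be a Jordan curve through $0$, with complementary domains $\Omega_\pm$. Let $f_\pm$ map the upper half-plane conformally onto $\Omega_\pm$, with $f_\pm(0)=0$. The map $f_\pm$ has an *angular derivative* if $f_\pm(w)/w$ has a finite nonzero nontangential limit at $0$. We say that $\Gamma$ has a *tangent* at $0$ if there are opposite open half-planes $H_\pm$, bounded by a line through $0$, such that each compact subset of $H_\pm$ lies in $\Omega_\pm/r$ for all small $r$. Put
$$A^*(z)=\sup\{\beta(z,r)^2:\ r>0,\ \operatorname{dist}(z,\Gamma)\le r\le2|z|\}.$$
This involves only distances and areas.

**Theorem 2.** *Both $f_+$ and $f_-$ have angular derivatives at $0$ if and only if all of the following hold:*

(a) *$\Gamma$ has a tangent at $0$;*

(b) *$A^*(z)|z|^{-2}$ is integrable near $0$;*

(c) *$V(r)$ has a finite limit as $r\to0$.*

*Condition (b) alone is equivalent to $J(0+)>0$.*

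For example, take a zigzag graph with slopes $\pm1$ and amplitude comparable to $|x|/\log(1/|x|)$. It has a tangent and a finite Carleson square function at $0$. But $A^*\gtrsim1$ within one amplitude of the graph, so (b) fails.

Theorem 2 concerns the two maps together. I do not claim a Euclidean criterion for a single map onto an arbitrary domain.

### A single domain containing the model

Consider the following two models $D$, with $X=\partial D$ divided into blocks $X_k$ of size $R_k$.

* **Half-space:** $D=\{x_N>0\}$, $h=x_N$, $R_k=2^k$, $X_k=X\cap\{2^k\le|x|<2^{k+1}\}$.
* **Cylinder:** $D=\{|x'|<1\}$, $h=e^{\alpha x_N}\phi_1(x')$, $R_k=1$, $X_k=X\cap\{k\le x_N<k+1\}$. Here $\phi_1>0$ is the first Dirichlet eigenfunction of the unit ball of $\mathbb R^{N-1}$, with eigenvalue $\alpha^2$, $\alpha>0$.

Extend $h$ by zero. Let $\Omega\supset D$ be any domain and $F=\mathbb R^N\setminus\Omega$. Fix a sufficiently small $\gamma=\gamma(N)>0$. Call $B(x,r)$ a *hole* if $\operatorname{cap}(F\cap\overline B(x,r),B(x,2r))<\gamma r^{N-2}$. Let
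$$s_k=\sup\sum_j(r_j/R_k)^N,$$
where the supremum is over families of disjoint holes with centres in $X_k$ and radii $r_j\le R_k/8$.

**Theorem 3.** *For the half-space, make no further assumption. For the cylinder, assume that the exterior is narrow: for each $r>0$ there is $T$ such that no hole of radius $r$ has its centre in $\{|x'|\ge1,\ x_N>T\}$.*

*Then $h$ has a harmonic majorant in $\Omega$ if and only if $\sum_{k\ge0}s_k<\infty$. In that case the least majorant is minimal and vanishes continuously at every regular finite boundary point.*

**Corollary 4.** *Let $a_n\uparrow\infty$ and $a_{n+1}-a_n\to0$. The domain (1.1) carries a positive harmonic function that vanishes on its boundary and majorizes $e^{\alpha x_N}\phi_1(x')$ on the cylinder if and only if $\sum(a_{n+1}-a_n)^2<\infty$. The function can be chosen minimal.*

### Tools

Apart from [ACF] and classical potential theory, we use the following result.

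**Stability theorem** [AKN1, Theorem 1.3, with $\rho=1/4$]. *Let $u_\pm\in H^1(B_2)$ be continuous, nonnegative and subharmonic, with $u_+u_-=0$, and let $J$ be their functional. There are $b_\pm>0$ and a unit vector $e$ with*
$$\sum_\pm\int_{B_1\setminus B_{1/4}}\big(u_\pm-b_\pm(e\cdot x)^\pm\big)^2\le C(N)\log\frac{J(1)}{J(1/4)}\sum_\pm\|u_\pm\|_{L^2(B_1)}^2 .$$

Section 4 follows De Giorgi's compactness scheme for excess decay. The stopping time and gluing in Section 5 follow the pattern of David and Semmes [DS].

## 2. Preliminaries

For $a=(a^+,a^-)\in(0,\infty)^2$, put $u_a=a^+u^+-a^-u^-$ and
$$d(r)^2=\inf_{a,\ |e|=1}r^{-N}\int_{B_r}|\nabla u_a-e|^2 .$$
We add a fourth condition:

(iv) *(D) holds and $\int_0d(r)^2\,dr/r<\infty$.*

We shall prove (i)$\Leftrightarrow$(iv) and (ii)$\Rightarrow$(iv)$\Rightarrow$(iii)$\Rightarrow$(ii). Since $r^Np(r)$ and $r^Nd(r)^2$ are nondecreasing, the integrals in (ii) and (iv) may be replaced by sums along any geometric sequence. When (D) is assumed, constants may depend on it unless they are called dimensional.

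A nonnegative subharmonic function $f$ satisfies the standard estimate
$$\int_{B_{2/3}}|\nabla f|^2|x|^{2-N}\le C\int_{B_1}f^2.\tag{2.1}$$

Call $f$ *admissible* in a ball $B$ if $f\in C(B)\cap H^1(B)$ and $f=0$ on $E\cap B$. The truncations $(f-\varepsilon)^+-(f+\varepsilon)^-$ vanish near $E$ and tend to $f$ in $H^1$. This gives the first two facts below.

**(F1)** If $f$ is admissible, then $f1_{\Omega_\pm}\in H^1(B)$, with gradient $1_{\Omega_\pm}\nabla f$.

**(F2)** If $f$ also has compact support, then $\int\nabla u^\pm\cdot\nabla f=0$. Hence $\int(\nabla u_a-e)\cdot\nabla f=0$ for every constant vector $e$.

**(F3)** Suppose both $\Omega_\pm$ have measure at least $\tau r^N$ in $B=B(x,r)$. Then $\|f\|_{L^2(B)}\le C_\tau r\|\nabla f\|_{L^2(B)}$ for admissible $f$, and $\kappa(x,r)\ge c_\tau$.

Indeed, each of $f1_{\Omega_\pm}$ vanishes on a fixed fraction of $B$, so Poincaré's inequality applies to it. For the second assertion, apply the first to $1-\psi$, where $\psi$ is a test function for the capacity, and use $\|\psi\|_2\le Cr\|\nabla\psi\|_2$.

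**(F4)** If $v$ is admissible in $B_{2r}$, then
$$\int_{B_r}|\nabla u_a-e|^2\le C(N)\int_{B_{2r}}\big(r^{-2}|u_a-v|^2+|\nabla v-e|^2\big).$$
This follows from (F2) with $f=\zeta^2(u_a-v)$, where $\zeta$ is a cutoff.

## 3. The slope formula and (i)$\Leftrightarrow$(iv)

Let $\mathcal A=\{1/4<|x|<1\}$. Given pairs $a_k$ and unit vectors $e_k$ for large $k$, write
$$U_k(x)=2^ku_{a_k}(2^{-k}x),\qquad w_k=U_k-e_k\cdot x,\qquad\delta_k=\|w_k\|_{L^2(\mathcal A)}.$$
With $q_k^\pm=a_{k+1}^\pm/a_k^\pm$ we have
$$U_{k+1}^\pm(x)=2q_k^\pm U_k^\pm(x/2).\tag{3.1}$$

Fix a smooth radial function $\chi$ that equals $0$ for $|x|\le1/2$, equals $1$ for $|x|\ge1$, and is strictly increasing in between. Put
$$\varphi(x)=(\chi(2x)-\chi(x))|x|^{-N},\qquad\mathcal E_k=\int\varphi|\nabla w_k|^2 .$$
The function $\varphi$ is positive in $\mathcal A$ and zero elsewhere.

**Lemma 5.** *Suppose $\sum\delta_k^2<\infty$. Then, as $n\to\infty$,*
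$$\log a_n^\pm=2c_N\sum_{k<n}\int\varphi\Big(1_{\{\pm U_k>0\}}(|\nabla w_k|^2-1)+\tfrac12\Big)+\mathrm{const}+o(1),\tag{3.2}$$
$$\log(a_n^+a_n^-)=2c_N\sum_{k<n}\mathcal E_k+\mathrm{const}+o(1).\tag{3.3}$$
*Moreover, $|q_k^\pm-1|+|e_{k+1}-e_k|\le C(\delta_k+\delta_{k+1})$ for large $k$.*

*Proof.* For $j=0,1$ define the vectors
$$M_jf=-c_N\int f\,\Delta\big(\chi(2^jx)\,x|x|^{-N}\big)\,dx.$$
Since $x|x|^{-N}$ is harmonic, the kernels are bounded, odd and supported in $\overline{\mathcal A}$. Scaling gives $M_1f=M_0(2f(\cdot/2))$. For $L=e\cdot x$, Green's formula gives $M_jL=e$. Also $M_j|L|=0$, so $M_jL^\pm=\pm e/2$. Therefore
$$M_jU_k^\pm=\pm e_k/2+O(\delta_k),\qquad M_0U_{k+1}^\pm=q_k^\pm M_1U_k^\pm.\tag{3.4}$$
This proves the last assertion of the lemma.

Now write $f=U_k^+$, $e=e_k$, $L=e\cdot x$ and $w=w_k$. Taylor expansion at $e/2$ gives
$$\log|M_1f|-\log|M_0f|=2e\cdot(M_1f-M_0f)+O(\delta_k^2)=-2c_N\int f\Delta(\varphi L)+O(\delta_k^2).\tag{3.5}$$
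Testing (F2) with $\varphi f$ gives $\int\varphi|\nabla f|^2=\frac12\int f^2\Delta\varphi$. Hence
$$\int_{\{f>0\}}\varphi(|\nabla w|^2-1)=\tfrac12\int f^2\Delta\varphi+2\int f\,\partial_e\varphi .$$
Checking the signs of $U_k$ and $L$ shows that $|f^2-2Lf+(L^+)^2|\le w^2$ pointwise. Moreover, $\frac12\int(L^+)^2\Delta\varphi=\int_{\{L>0\}}\varphi=\frac12\int\varphi$. Thus
$$\int_{\{f>0\}}\varphi(|\nabla w|^2-1)+\tfrac12\int\varphi=\int f\Delta(\varphi L)+O(\delta_k^2).$$
Insert this in (3.5), use (3.4), and sum over $k$. The terms $\log|M_0U_k^+|$ telescope and tend to $\log\frac12$. This proves (3.2) for the plus sign, and the other sign is symmetric.

Adding the two formulas gives (3.3), because $|\nabla w_k|=1$ almost everywhere on $\{U_k=0\}$. ∎

**Proof that (i) implies (iv) and (1.2).** Normalize each of $u^\pm(2^{-k}\cdot)$ to have norm $1$ in $L^2(B_1)$. Their squares are subharmonic, so their norms in $L^2(\mathcal A)$ are at least $1/2$.

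Apply the stability theorem. Since $\sum_k\log\big(J(2^{-k})/J(2^{-k-2})\big)<\infty$, the resulting $b_\pm$ are bounded above and below for large $k$. Dividing by them, we obtain $a_k,e_k$ with
$$\sum\delta_k^2<\infty,\qquad\|U_k\|_{L^2(B_1)}\le C.$$
By (2.1), $J(2^{-k-1})\le C(a_k^+a_k^-)^{-2}$. So $a_k^+a_k^-$ is bounded above, and (3.3) gives $\sum\mathcal E_k<\infty$.

The numbers $F_k=\|\nabla w_k\|_{L^2(B_{2/3})}$ are bounded, by (2.1). On $B_{2/3}\setminus B_{1/3}$ we have $\varphi\ge c$. On $B_{1/3}$ we use (3.1) and the last assertion of Lemma 5. This gives
$$F_k\le2^{-N/2}F_{k+1}+C\big(\mathcal E_k^{1/2}+\delta_k+\delta_{k+1}\big).$$
Iterating shows that $(F_k)\in\ell^2$, and so $\sum d(2^{-k})^2<\infty$. Also $w_k\to0$ in $H^1(B_{2/3})$, so both sets $\Omega_\pm$ have density $1/2$ at $0$. This proves (iv).

Since $\sum\mathcal E_k<\infty$, the product $a_n^+a_n^-$ has a positive limit. Subtracting the two formulas (3.2) gives
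$$\log\frac{a_n^+}{a_n^-}=-2c_N\int_{B_1}\chi(2^nx)\,\frac{\operatorname{sgn}u}{|x|^N}\,dx+\mathrm{const}+o(1).$$
For $2^{-n-2}\le r\le2^{-n-1}$, the right side equals $-2V(r)+\mathrm{const}+o(1)$. Indeed, both cutoffs are radial, and $\operatorname{sgn}U_n-\operatorname{sgn}(e_n\cdot x)\to0$ in $L^1(\mathcal A)$. Thus $1/a_n^\pm\sim C_\pm\exp(\pm V(r))$, and (1.2) follows from $w_n\to0$. ∎

**Proof that (iv) implies (i).** Choose $a_k,e_k$ so that the numbers $F_k=\|\nabla w_k\|_{L^2(B_1)}$ are square summable. Let $t_k$ be the mean of $U_k$ on $B_1$. Then
$$\|U_k-e_k\cdot x-t_k\|_{L^2(B_1)}\le CF_k.$$
We have $t_k\to0$. Otherwise, along a subsequence, one sign of $U_k$ would asymptotically fill a fixed ball about $0$, contrary to (D).

Compare gradients in (3.1) on $B_1\cap\{\pm U_{k+1}>0\}$, whose measure is bounded below. This gives $|q_k^\pm e_k-e_{k+1}|\le C(q_k^\pm F_k+F_{k+1})$, so $q_k^\pm=1+O(F_k+F_{k+1})$. Taking means in (3.1) now yields
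$$t_{k+1}=2t_k+O(F_k+F_{k+1}).$$
Thus $|t_k|\le\frac12|t_{k+1}|+C(F_k+F_{k+1})$, and $(t_k)\in\ell^2$. Hence $\sum\delta_k^2<\infty$.

Since $\mathcal E_k\le CF_k^2$, formula (3.3) shows that $a_k^+a_k^-$ is bounded. Finally, $\|\nabla U_k^\pm\|_{L^2(B_1)}\ge c$, so $J(2^{-k})\ge c(a_k^+a_k^-)^{-2}$. ∎

## 4. Proof that (ii) implies (iv)

Assume (ii). In particular, $p(r)\to0$. Given $r_n\to0$, we write $\Omega^n_\pm=\Omega_\pm/r_n$ and $E^n=E/r_n$, and admissibility refers to $E^n$.

**Lemma 6.** *Let $v_n$ be admissible in $B_1$, with $\|\nabla v_n-e_n\|_2\to0$ and $|e_n|=1$. Along a subsequence there is a unit vector $e$ such that $1_{\Omega_\pm^n}\to1_{B^\pm}$ almost everywhere in $B_1$, where $B^\pm=B_1\cap\{\pm e\cdot x>0\}$, and $v_n$ tends in $H^1$ to $e\cdot x$ or to $-e\cdot x$.*

*Proof.* By (D) and (F3), we may assume that $v_n\to L$ in $H^1$ and almost everywhere, where $L$ is affine and $|\nabla L|=1$. By (F1), we may also assume that $v_n1_{\Omega_\pm^n}$ converges almost everywhere to some $f_\pm\in H^1$.

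Then $1_{\Omega^n_\pm}\to f_\pm/L$. Off $\{L=0\}$ this limit is locally in $H^1$ and takes only the values $0$ and $1$. It is therefore constant on each side of $\{L=0\}$. By (D), both limit sets have positive measure in every ball about $0$. They are disjoint, so $L(0)=0$ and they are the two half-balls. ∎

Replacing $(v_n,e_n)$ by its negative if necessary, we arrange that $v_n\to e\cdot x$.

**Lemma 7.** $\liminf_{r\to0}d(r)=0$.

*Proof.* Let $m(r)>0$ be a median of $u$ on $\Omega_+\cap B_r$. We first claim that $m(r/2)\ge c\,m(r)$ for small $r$.

If not, choose $r_n\to0$ with $m(r_n/2)/m(r_n)\to0$, and put $g_n=u^+(r_n\cdot)/m(r_n)$. Since $p(r_n)\to0$, there are functions $v_n$ as in Lemma 6. Fix domains $K\Subset K'\Subset B^+$ with $|B^+\setminus K|<|B_{1/2}|/8$. Then $K$ contains a set on which $g_n\ge1$ and a set on which $g_n=o(1)$, both of measure bounded below.

The function $1-v_n/(e\cdot x)$ equals $1$ on $E^n\cap B^+$ and tends to $0$ in $H^1_{\rm loc}(B^+)$. Hence $\operatorname{cap}(E^n\cap\overline{K'},B_1)\to0$. Taking equilibrium potentials of slightly larger sets, we obtain superharmonic functions $\psi_n\ge0$ that equal $1$ near $E^n\cap\overline{K'}$ and tend to $0$ in $L^2$.

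The function $\min(g_n+\psi_n,1)$ is superharmonic in $K'$, and equals $1$ where $g_n\ge1$. By the weak Harnack inequality it is bounded below on $K$, uniformly in $n$. This is impossible on the set where $g_n=o(1)$, so the claim holds.

The same argument applies to $u^-$. Consequently $\|u^\pm\|_{L^2(B_r)}\ge r^C$ for small $r$. There is therefore a sequence $r_n\to0$ along which the product of these two norms is at most a constant times its value at $r_n/2$. Both norms are monotone in $r$, so each has this doubling property.

Apply Lemma 6 along this sequence. Let $g_n^\pm$ be $u^\pm(r_n\cdot)$, normalized in $L^2(B_1)$. By Caccioppoli's inequality, a subsequence converges weakly in $H^1_{\rm loc}$ and strongly in $L^2_{\rm loc}$ to $g^\pm\ge0$. The limits are nonzero by doubling, and $g^\pm=0$ on $B^\mp$. Testing (F2) with $\zeta v_n$, for $\zeta\in C_c^\infty(B^\pm)$, shows that $g^\pm$ is harmonic in $B^\pm$. Reflection and Hopf's lemma give
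$$g^\pm=c_\pm(e\cdot x)^\pm+O(|x|^2),\qquad c_\pm>0.$$
Apply (F4) on $B_\theta$ to $g_n^+/c_+-g_n^-/c_-$ and $v_n$. We get $\limsup_n d(\theta r_n)\le C\theta$, with $C$ independent of the small number $\theta$. ∎

**Lemma 8.** *There are $\theta\in(0,1/4)$, $\varepsilon>0$ and $C$ such that*
$$d(\theta r)\le\tfrac12d(r)+C\sqrt{p(r)}\qquad\text{whenever }r<\varepsilon\text{ and }d(r)<\varepsilon .$$

*Proof.* We choose the dimensional constant $\theta$ at the end. If the assertion fails for this $\theta$, there are $r_n\to0$ with $d_n=d(r_n)\to0$ and
$$d(\theta r_n)>\tfrac12d_n+n\sqrt{p(r_n)}.\tag{4.1}$$
Since $d(\theta r_n)\le\theta^{-N/2}d_n$, we have $d_n>0$ and $\sqrt{p(r_n)}=o(d_n)$.

On $B_1$ choose $U_n=u_{a_n}(r_n\cdot)/r_n$, admissible $v_n$, and unit vectors $e_n,e_n'$ with
$$\|\nabla U_n-e_n\|_2\le2d_n,\qquad\|\nabla v_n-e_n'\|_2=o(d_n).$$
Lemma 6 applies to both sequences, and $U_n>0$ on $\Omega_+^n$. So we may assume that both $U_n$ and $v_n$ tend to $e\cdot x$.

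Put $\sigma_n=d_n+|e_n-e_n'|$ and $z_n=(U_n-v_n)/\sigma_n$. By (F3), $z_n$ is bounded in $H^1$. Along a subsequence,
$$z_n\rightharpoonup z,\qquad(e_n-e_n')/\sigma_n\to\xi,\qquad d_n/\sigma_n\to\lambda=1-|\xi| .$$
Here $\xi\perp e$ and $\|\nabla z-\xi\|_2\le2\lambda$.

By (F1), $z_n1_{\Omega_+^n}$ is bounded in $H^1$. Thus $z1_{B^+}\in H^1(B_1)$, which means that $z$ has zero trace on $\{e\cdot x=0\}$. Since $\xi$ is tangent to this plane, the trace and Poincaré inequalities give $|\xi|\le C(N)\|\nabla z-\xi\|_2$. Hence $\lambda\ge c(N)>0$.

For $\zeta\in C_c^\infty(B_1)$, (F2) gives $\int(\nabla U_n-e_n)\cdot\nabla(\zeta v_n)=0$. Dividing by $\sigma_n$ and passing to the limit gives $\int\nabla z\cdot\nabla(\zeta\,e\cdot x)=0$. So $z$ is harmonic in both half-balls. By reflection,
$$|z-c_+(e\cdot x)^++c_-(e\cdot x)^-|\le C(N)|x|^2\quad\text{in }B_{1/2}$$
for some real numbers $c_\pm$.

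For large $n$, the function $\tilde U_n=(1-\sigma_nc_+)U_n^+-(1-\sigma_nc_-)U_n^-$ is a competitor in the definition of $d$. Moreover, $(\tilde U_n-v_n)/\sigma_n$ tends in $L^2$ to the function just estimated. By (F4),
$$d(\theta r_n)\le(C\theta+o(1))\sigma_n\le(C'\theta+o(1))d_n,$$
with $C'$ dimensional. Choosing $C'\theta<1/2$ contradicts (4.1). ∎

By Lemma 7, we can choose $r<\varepsilon$ with $d(r)<\varepsilon$ and $C\sqrt p<\varepsilon/2$ on $(0,r]$. Lemma 8 then applies at every scale $\theta^jr$. It gives
$$\sum_jd(\theta^jr)^2\le Cd(r)^2+C\sum_jp(\theta^jr)<\infty,$$
which is (iv).

## 5. The geometric condition

Put $A_R(x)=\sup_{0<r\le R}\kappa(x,r)\beta(x,r)^2$. Throughout this section $R$ is small.

### Proof that (iv) implies (iii)

**Lemma 9.** $\displaystyle\int_{B_R}A_R\le C\int_{B_{30R}}|\nabla u_a-e|^2$ *for every $a$ and every unit vector $e$.*

*Proof.* Put $U=u_a$ and $g=|\nabla U-e|1_{B_{30R}}$. Let $\mathcal M$ be the Hardy–Littlewood maximal operator, and let
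$$\mathcal G=\{x\in B_R:\mathcal Mg(x)\le\eta\},$$
where $\eta$ is a small dimensional constant. Since $A_R$ is bounded and $|B_R\setminus\mathcal G|\le C\int g^2$, it suffices to integrate over $\mathcal G$.

Put $L_x(y)=U(x)+e\cdot(y-x)$. The usual telescoping of Poincaré inequalities gives
$$\rho^{-N}\int_{B(x,\rho)}|U-L_x|\le C\rho\,\mathcal Mg(x)\qquad(\rho\le29R).\tag{5.1}$$
For small $\eta$, this implies that $U$ is $2$-Lipschitz on $\mathcal G$. Fix $x\in\mathcal G$ and $r\le R$.

*Case 1: $|U(x)|\le10r$.* Then $L_x$ is a competitor for $\beta(x,r)$. Let $f=\zeta(U-L_x)$, where $\zeta$ is a cutoff equal to $1$ on $B(x,20r)$ and supported in $B(x,21r)$. The mismatch set lies in $\{|L_x|\le|f|\}$. On almost every line parallel to $e$, this set has length at most $2\sup|f|\le\int|\partial_ef|$, both taken along the line. By (5.1),
$$\beta(x,r)\le r^{-N}\int|\nabla f|\le C\mathcal Mg(x).$$

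*Case 2: $|U(x)|>10r$.* Let $m$ be the mean of $U-L_x$ on $B(x,2r)$. By (5.1), $|m|\le r$. Thus $|U-L_x-m|>|U(x)|/2$ on $E\cap B(x,2r)$. A cutoff and Poincaré's inequality give
$$\operatorname{cap}\big(E\cap\overline B(x,\tfrac32r),B(x,2r)\big)\le\frac C{U(x)^2}\int_{B(x,2r)}g^2.\tag{5.2}$$
Hence $\kappa(x,r)\le C\,T(x)$, where
$$T(x)=\frac1{U(x)^2}\int_{|y-x|<|U(x)|/5}\frac{g(y)^2}{|x-y|^{N-2}}\,dy,$$
and $T(x)=0$ if $U(x)=0$.

Fix $y$. If $x_1,x_2\in\mathcal G$ both satisfy $|y-x_i|<|U(x_i)|/5$, then
$$|U(x_1)-U(x_2)|\le\tfrac25\big(|U(x_1)|+|U(x_2)|\big).$$
So the values $|U(x_i)|$ are comparable. Fubini's theorem now gives $\int_{\mathcal G}T\le C\int g^2$. Since $A_R\le C((\mathcal Mg)^2+T)$ on $\mathcal G$, the maximal theorem finishes the proof. ∎

Since $A\le A_{2R}$ on $B_R$, Lemma 9 gives $\int_{B_R\setminus B_{R/2}}A|x|^{-N}\le Cd(60R)^2$. Summing over dyadic $R$ proves (iii).

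### Proof that (iii) implies (ii)

We show, assuming (D), that
$$R^Np(R)\le C\int_{B_{CR}}A.\tag{5.3}$$
Condition (ii) then follows by Fubini's theorem.

**Step 1: large radii.** Suppose $|x|<r/2$ and $r\le|y|\le2r$. By (D) and (F3), $\kappa(y,2|y|)\ge c$.

Let $L$ be optimal for $\beta(y,2|y|)$. If its zero set meets $B_r$, then $L$ is a competitor for $\beta(x,r)$. Otherwise $\beta(y,2|y|)\ge c$, by (D). In both cases $\beta(x,r)^2\le CA(y)$. Averaging over $y$ gives
$$A_R(x)\le A(x)+C\int_{2|x|<|y|<2R}A(y)|y|^{-N}dy.$$
Hence $\int_{B_R}A_R\le C\int_{B_{2R}}A$.

Let $Q_0=[-R,R)^N$. For a dyadic subcube $Q$ with centre $x_Q$ and diameter $r_Q$, put $B_Q=B(x_Q,21r_Q)$. Put $\tilde A=A_{22r_{Q_0}}$ and $m_Q=\inf_Q\tilde A$. By the estimate just proved, (5.3) will follow from
$$R^Np(R)\le C\int_{Q_0}\tilde A.$$

**Step 2: balanced cubes.** Call $Q$ *balanced* if $|\Omega_\pm\cap B_Q|\ge\tau r_Q^N$ for both signs. Using (D), fix $\tau<|B_1|$ so that $Q_0$ is balanced for all small $R$.

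If $Q$ is not balanced, then $\beta(x,r_Q)\ge\tau$ for $x\in Q$. This is because each side of a competing hyperplane contains a ball of radius $5r_Q$ inside $B(x,20r_Q)\subset B_Q$. Therefore
$$\kappa(x,r_Q)\le C\tilde A(x)\qquad(x\in Q).\tag{5.4}$$

If $Q$ is balanced, then $\kappa(x,22r_Q)\ge c$ on $Q$, by (F3). Taking optimizers for $\beta(x,22r_Q)$, and a limit if necessary, we obtain an affine function $L_Q$ with
$$|\nabla L_Q|=1,\qquad|L_Q(x_Q)|\le Cr_Q,\qquad\operatorname{mis}(L_Q,10B_Q)\le Cm_Q^{1/2}r_Q^N.\tag{5.5}$$

If $Q,Q'$ are balanced cubes of comparable size and $B_Q\subset10B_{Q'}$, then
$$\sup_{B_Q}|L_Q-L_{Q'}|\le Cr_Q\big(m_Q^{1/2}+m_{Q'}^{1/2}\big).\tag{5.6}$$
This is trivial unless $m_Q+m_{Q'}$ is small. In that case balancedness forces $\{L_Q=0\}$ to meet $(1-c)B_Q$. By elementary geometry, the part of $B_Q$ where $L_Q$ and $L_{Q'}$ differ in sign then has measure at least
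$$c\,r_Q^N\min\Big(1,\ r_Q^{-1}\sup_{B_Q}|L_Q-L_{Q'}|\Big).$$
Comparing with (5.5) gives (5.6).

**Step 3: a stopping time.** Let $\mathcal T$ consist of the cubes $Q$ such that every dyadic $Q'$ with $Q\subset Q'\subset Q_0$ is balanced and has $m_{Q'}\le\eta$. The constant $\eta$ is chosen below. If $Q_0\notin\mathcal T$, then $m_{Q_0}>\eta$ and the competitor $v=0$ suffices. So assume $Q_0\in\mathcal T$.

Let $\mathcal S$ consist of the cubes outside $\mathcal T$ whose parents are in $\mathcal T$. These cubes are disjoint. Each satisfies (5.4), since it is either unbalanced or has $m_Q>\eta$.

Fix an integer $n$. If $\eta$ is small in terms of $n$, then (5.5) shows that, for $Q\in\mathcal T$, each balanced cube $Q'$ lying $n$ generations below $Q$ has $B_{Q'}\cap\{L_Q=0\}\ne\emptyset$. These cubes have total volume at most $C2^{-n}|Q|$. Choose $n$ with $C2^{-n}\le2^{-n/2}$, and then choose $\eta$. Iteration gives
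$$\sum_{Q'\in\mathcal T,\ Q'\subset Q,\ r_{Q'}=2^{-j}r_Q}|Q'|\le C2^{-j/2}|Q|.\tag{5.7}$$
Apply this to the maximal cubes of $\mathcal T$ with $m_Q>t$, and integrate in $t$. We get $\sum_{\mathcal T}m_Q|Q|\le C\int_{Q_0}\tilde A$.

Put $e=\nabla L_{Q_0}$. By (5.6) and Cauchy–Schwarz,
$$|\nabla L_Q-e|^2\le C\sum_{Q'\supset Q}(r_{Q'}/r_Q)^{1/4}m_{Q'}\qquad(Q\in\mathcal T).$$
Using (5.7) again, we obtain
$$\sum_{Q\in\mathcal T}\big(|\nabla L_Q-e|^2+m_Q\big)|Q|\le C\int_{Q_0}\tilde A.\tag{5.8}$$

**Step 4: gluing.** The function $\varrho(x)=\inf_{Q\in\mathcal T}(r_Q+\operatorname{dist}(x,Q))$ is $1$-Lipschitz. For every $j$, its zero set $Z$ is covered by the closures of the generation-$j$ cubes of $\mathcal T$. So $|Z|=0$, by (5.7). Every point of $Q_0\setminus Z$ lies in a cube of $\mathcal S$.

Take a Whitney cover of $\overline{Q_0}\setminus Z$ by balls $B^i=B(x_i,\varrho(x_i)/10)$ of bounded overlap, with $x_i\in\overline{Q_0}$. Take a subordinate partition of unity $\zeta_i$ with $|\nabla\zeta_i|\le C/\varrho(x_i)$. Passing to an ancestor if necessary, choose $Q_i\in\mathcal T$ with
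$$\varrho(x_i)/2\le r_{Q_i}\le2\varrho(x_i),\qquad\operatorname{dist}(x_i,Q_i)\le2\varrho(x_i).$$
Each cube is chosen a bounded number of times, and $B^i\subset B_{Q_i}$. If $B^i$ meets $B^j$, then $r_{Q_i}\le5r_{Q_j}$ and $B_{Q_i}\subset10B_{Q_j}$.

Define $Y=\sum_i\zeta_iL_{Q_i}$ off $Z$, and $Y=0$ on $Z$. On $B^i\cap Q_0$,
$$\nabla Y-e=\sum_j\zeta_j(\nabla L_{Q_j}-e)+\sum_j(L_{Q_j}-L_{Q_i})\nabla\zeta_j .$$
We have $|Y|\le C\varrho$, and $|\nabla Y|\le C$ off $Z$. Thus $Y$ is Lipschitz on $Q_0$. By (5.6) and (5.8),
$$\int_{Q_0}|\nabla Y-e|^2\le C\int_{Q_0}\tilde A.$$

**Step 5: vanishing on $E$.** Let $\varepsilon>0$. For $P\in\mathcal S$, estimate (5.4) provides a smooth function $0\le\psi_P\le1$, equal to $1$ on $E\cap P$ and supported in a ball of radius $2r_P$ centred in $P$, such that
$$r_P^2\int|\nabla\psi_P|^2\le C(m_P+\varepsilon)|P|.$$
On its support, $\varrho\le4r_P$ and so $|Y|\le Cr_P$. Poincaré's inequality gives
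$$\int_{Q_0}|\nabla(|Y|\psi_P)|^2\le C(m_P+\varepsilon)|P|.$$

Let $W=\sup_{P\in\mathcal S}|Y|\psi_P$. It is a uniform limit of finite maxima, so it is continuous. Moreover,
$$0\le W\le|Y|,\qquad W=|Y|\text{ on }E\cap Q_0,\qquad\int_{Q_0}|\nabla W|^2\le C\int_{Q_0}(\tilde A+\varepsilon).$$
The function $v=(Y-W)^+-(Y+W)^-$ is admissible, and $|\nabla v-\nabla Y|\le|\nabla W|$ almost everywhere. Letting $\varepsilon\to0$ proves (5.3).

This completes the proof of Theorem 1. ∎

## 6. Proof of Theorem 2

Near $0$, put $u=\pm\operatorname{Im}f_\pm^{-1}$ on $\Omega_\pm$ and $u=0$ on $\Gamma$. This function is continuous by Carathéodory's theorem.

Lemma 9 remains true if $\kappa(x,r)$ is replaced by the indicator of $\{\operatorname{dist}(x,\Gamma)\le r\}$. Only Case 2 uses $\kappa$. In that case $\Gamma$ crosses the annulus $r<|y-x|<3r/2$, so the capacity in (5.2) is bounded below. Hence $J(0+)>0$ implies (b).

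Conversely, assume (b). Since $A^*(z)\ge\beta(z,2|z|)^2$, every small dyadic annulus contains a point $z$ where $\beta(z,2|z|)$ is small. This gives (D). Also $A\le CA^*$, so Theorem 1 gives $J(0+)>0$.

By Rouché's theorem, $f_\pm$ has angular derivative $\lambda_\pm$ exactly when the following holds: compact subsets of $H_\pm=\lambda_\pm\{\operatorname{Im}w>0\}$ eventually lie in $\Omega_\pm/r$, and
$$f_\pm^{-1}(rz)/r\to z/\lambda_\pm\quad\text{locally uniformly in }H_\pm.\tag{6.1}$$

Suppose both angular derivatives exist. The half-planes $H_\pm$ are disjoint, which gives (a). By (6.1), $J(0+)>0$, which gives (b). The vector $e(r)$ in (1.2) must tend to the inner normal of $H_+$. Comparing (1.2) with (6.1) then gives (c).

Conversely, assume (a)–(c). By (b), formula (1.2) holds. By (a) and (c), $u^\pm(rz)/r$ converges in $L^2(B_1)$ to a positive multiple of $(e\cdot z)^\pm$, where $e$ is the inner normal of $H_+$. By harmonicity and scaling, the gradients converge locally uniformly in $H_\pm$. Thus $(f_\pm^{-1})'$ has a finite nonzero limit at $0$ in closed subsectors of $H_\pm$. Integrating along rays gives (6.1). ∎

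## 7. Proofs of Theorem 3 and Corollary 4

Let $\sigma$ be surface measure on $X$, so that $\Delta h=|\nabla h|\sigma$, with the gradient taken from inside $D$. Let $P(x,y)$ be the Poisson kernel of $D$, and let $P[f]$ denote the Poisson integral.

For the cylinder we use the standard estimates (see [GP, §2.1])
$$P(0,y)\asymp e^{-\alpha|y_N|},\qquad\int_{D\cap\{|x_N-t|<1\}}P(x,y)\,dx\le Ce^{-\alpha|y_N-t|}.\tag{7.1}$$
We also use Maz'ya's capacitary Poincaré inequality [M, §14.1]. If $B=B(x,r)$ is not a hole, and $f$ is a continuous $H^1_{\rm loc}$ function vanishing on $F$, then
$$\|f\|_{L^2(B)}\le Cr\|\nabla f\|_{L^2(B)}.\tag{7.2}$$

### Necessity

Let $v$ be a harmonic majorant of $h$. Let $B=B(x,r)$ be a hole with $x\in X_k$ and $r\le R_k/8$.

Take a capacity test function $\psi$, equal to $1$ near $F\cap\overline B$, with energy less than $\gamma r^{N-2}$. Take a cutoff $\zeta$ supported in $B$ and equal to $1$ on $\frac12B$. The trace inequality gives $\int_B\psi\,d\sigma\le C\gamma^{1/2}r^{N-1}$. So, for small $\gamma$, the function $f=r\zeta(1-\psi)\in C_c^\infty(\Omega\cap B)$ satisfies
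$$\int f\,d\sigma\ge cr^N,\qquad\int|\nabla f|^2\le Cr^N.$$
In particular, $v-h$ is a nonconstant nonnegative superharmonic function on $\Omega$. Thus $\Omega$ has a Green function $G$, which we extend by zero. Cauchy–Schwarz in the Dirichlet inner product gives
$$\iint_{B\times B}G\,d\sigma\,d\sigma\ge cr^N.$$

Fix $x_0\in D$. By the Riesz decomposition,
$$v(x_0)\ge\int_{X\cap\Omega}P(x_0,x)v(x)\,d\sigma(x)\ge\iint P(x_0,x)G(x,y)|\nabla h(y)|\,d\sigma(x)\,d\sigma(y).$$
If $x,y\in X$ are within $R_k/8$ of $X_k$, then $P(x_0,x)|\nabla h(y)|\ge cR_k^{-N}$. These neighbourhoods have bounded overlap. Summing over disjoint holes gives $\sum s_k\le Cv(x_0)$.

### Sufficiency

Assume $\sum s_k<\infty$, and put $\bar s_k=s_{k-1}+s_k+s_{k+1}$.

**Step 1: a trace inequality.** Let $k$ be large, and rescale so that $R_k=1$. We claim that
$$\int_{X_k}|f|\,d\sigma\le Cs_k^{1/2}\|\nabla f\|_2\qquad(f\in C_c^\infty(\Omega)).\tag{7.3}$$
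Since $s_k<8^{-N}$, no ball $B(x,1/8)$ with $x\in X_k$ is a hole. Fix a small dyadic number $\varepsilon$. Let $r(x)$ be the least dyadic radius in $[\varepsilon,1/8]$ for which $B(x,r(x))$ is not a hole. Then either $r(x)=\varepsilon$ or $B(x,r(x)/2)$ is a hole.

Besicovitch's theorem covers $X_k$ by a bounded number of disjoint families of these balls $B^j$. Their radii satisfy $\sum r_j^N\le C(s_k+\varepsilon)$. By (7.2) and the usual trace inequality,
$$\int_{B^j}|f|\,d\sigma\le Cr_j^{N/2}\|\nabla f\|_{L^2(B^j)}.$$
Summing, applying Cauchy–Schwarz and letting $\varepsilon\to0$ proves (7.3).

**Step 2: a boundary estimate.** Let $W_k$ be the $R_k/4$-neighbourhood of $X_k$. We claim that, for large $k$, every continuous subharmonic $v\ge0$ on $\mathbb R^N$ that vanishes on $F$ satisfies
$$\int_{X_k}v\,d\sigma\le C\bar s_kR_k^{N-1}\sup_{W_k}v.\tag{7.4}$$
Normalize so that $R_k=1$ and $\sup_{W_k}v=1$. Let $g\in H_0^1(\Omega\cap W_k)$ solve $-\Delta g=\sigma$. Then $g\ge0$, and (7.3) gives $\int g\,d\sigma=\|\nabla g\|_2^2\le C\bar s_k$.

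Choose a smooth $\Psi_0\ge0$ that vanishes on $X_k$ and equals $1$ near $\partial W_k$. Put
$$\Psi=\Psi_0+C_1\big(1-e^{-4N\operatorname{dist}(\cdot,X)}\big).$$
For a large dimensional $C_1$, we have $\Delta\Psi\le C_2\sigma$ in $W_k$. Also $(v-\Psi)^+\in H_0^1(\Omega\cap W_k)$. The weak maximum principle gives $v\le\Psi+C_2g$. Integrating over $X_k$ proves (7.4).

**Step 3: a uniform bound.** Exhaust $\Omega$ by bounded smooth domains, and let $v_n$ be the Poisson modification of $h$ in the $n$th domain. The functions $v_n$ increase with $n$. They are continuous, subharmonic and zero on $F$, and each $v_n-h$ has compact support. We bound $v_n$ independently of $n$. Below, $m$ and $K-m$ are large integers.

*The half-space.* Put $\Lambda=\sup_{R\ge2^K}R^{-1}\sup_{B_R}v_n<\infty$. On both sides of $X$ we have $v_n(x)\le h(x)+P[v_n](x',|x_N|)$. Average over $B_{2R}$ and use subharmonicity. This gives
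$$\Lambda\le C+C\int_X\frac{v_n(y)}{(2^K+|y|)^N}\,d\sigma(y).$$
On $\{|y|<2^{K-m}\}$ use $v_n\le2^K\Lambda$. On the remaining blocks use (7.4). We obtain
$$\Lambda\le C+C\Lambda\Big(2^{-m}+2^m\sum_{k\ge K-m}\bar s_k\Big).$$
Choosing first $m$ and then $K$ large gives $\Lambda\le2C$.

*The cylinder.* Put $S(t)=\sup_{x_N\le t}v_n$. By the maximum principle, $S(t)=\sup_{x_N=t}v_n$. Put $\Lambda=\sup_{t\ge K}e^{-\alpha t}S(t)<\infty$. For $x_N=t\ge K$ we have $v_n(x)\le C\int_{B(x,1)}v_n$.

Given $\varepsilon>0$, take $K$ large. By narrowness, $B(x,1)\setminus D$ has a cover of bounded overlap by balls of radius $\varepsilon$ that are not holes. By (7.2) and Caccioppoli's inequality,
$$\int_{B(x,1)\setminus D}v_n\le C\varepsilon S(t+3).$$
In $D$ we have $v_n\le h+P[v_n]$, so (7.1) gives
$$\int_{B(x,1)\cap D}v_n\le Ce^{\alpha t}+C\int_Xe^{-\alpha|y_N-t|}v_n(y)\,d\sigma(y).$$
On $\{y_N<K-m\}$ use $v_n\le\Lambda e^{\alpha K}$. On the remaining blocks use (7.4). We obtain
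$$\Lambda\le C+C\Lambda\Big(\varepsilon+e^{-\alpha m}+e^{\alpha m}\sum_{k\ge K-m}\bar s_k\Big).$$
Choosing first $\varepsilon$ and $m$, and then $K$, gives $\Lambda\le2C$.

**Step 4: the limit.** The function $v=\lim v_n$ is the least harmonic majorant of $h$ in $\Omega$. The $v_n$ are locally uniformly bounded on $\mathbb R^N$ and vanish on $F$. A local barrier therefore shows that $v$ tends to $0$ at each regular finite boundary point.

In $D$ we have $v\le h+P[v]$ by monotone convergence. The reverse inequality holds because $v-h$ is nonnegative and harmonic there. So $v=h+P[v]$ in $D$.

Suppose $v=v'+v''$, where $v',v''\ge0$ are harmonic in $\Omega$ and are extended by zero. Then $v'-P[v']$ and $v''-P[v'']$ are nonnegative harmonic functions in $D$ whose sum is $h$. Since $h$ is minimal in $D$, they equal $th$ and $(1-t)h$ for some $t\in[0,1]$. Since $v$ is the least majorant, $v'\ge tv$ and $v''\ge(1-t)v$. Hence $v'=tv$, and $v$ is minimal. ∎

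### Proof of Corollary 4

If $|x'|\ge1$ and $|x_N-a_n|\le r/2$ for some $n$, then $F\cap B(x,r)$ contains an $(N-1)$-dimensional disc of radius $r/8$. For small $\gamma$, such a ball is not a hole. So the exterior is narrow, and every finite boundary point is regular by Wiener's criterion.

It also follows that holes centred on $X$ in a gap of length $\ell$ have radius at most $\ell$. For small $\ell$ they lie in a set of volume at most $C\ell^2$. Conversely, such a gap contains at least $c\ell^{2-N}$ disjoint balls of radius $\ell/3$ that are centred on $X$ and miss $F$. Hence $\sum s_k<\infty$ if and only if $\sum(a_{n+1}-a_n)^2<\infty$, and Theorem 3 applies. ∎
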